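\documentclass[12pt, onecolumn]{IEEEtran}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{cite}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\newcommand{\sinr}{{\rm SINR}}
\newcommand{\snr}{{\rm SNR}}
\newcommand{\bh}{{\bf h}}
\newcommand{\one}{{\bf 1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\R}{\mathcal{R}}

\begin{document}
\title{Multi-antenna Scheduling in Ad Hoc Networks: Constant-Factor Optimal Throughput in Every Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ad hoc networks are considered in which the links have arbitrary positions and lengths in the plane, the transmitters have one antenna and a common power, and the receivers apply MMSE filters to $n$ antennas. The main finding is that the best throughput of any schedule can be computed and achieved, to within a constant factor, in polynomial time. The constant does not depend on the number of links, their geometry, or $n$. The result also covers link scheduling with uniform power in the physical (SINR) model without fading, where the existence of a constant-factor algorithm has been a long-standing open problem and the known ratios were logarithmic. It extends to maximum-weight scheduling and, for one antenna, to multihop throughput. The proof replaces path loss by the potential of an electrical network, and uses the minimum principle to show that repeated energy minimization is nearly optimal. The same method settles a conjecture of Jindal, Andrews and Weber on the role of geometry: in every network, $n$ receive antennas shorten the optimal schedule by a factor of order $n$, up to an additive logarithmic term. That term is a constant for links of equal length, and it cannot be dropped in general.
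\end{abstract}

\section{Introduction}

Most of what is known about the throughput of ad hoc networks concerns random or regular layouts. Gupta and Kumar \cite{GupKum00} found the scaling law of randomly placed nodes. Jindal, Andrews and Weber \cite{JAW} showed that the density of simultaneous transmissions in a Poisson network grows linearly with the number of receive antennas, even though each transmitter has only one. After simulating a square grid, which stands in for a good medium access protocol, they conjectured that the linear gain holds in any reasonable geometry.

Behind this conjecture lies a more basic question. Given the positions of the links, how much traffic can the best medium access protocol carry? Even with one antenna and no fading, efficient algorithms have answered this only to within a logarithmic factor. The difficulty is that interference accumulates across scales: a long link can be silenced by a crowd of short links, none of which matters on its own.

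\subsection{Overview of Main Results}

We keep the channel, the receiver and the outage criterion of \cite{JAW}, and replace the Poisson process by an arbitrary set of $N$ links in the plane. A set of links is \emph{feasible} if all of them meet the outage constraint when they are active together. A schedule is a sequence of feasible sets.

Our main result (Theorem \ref{thm:main}) is a polynomial-time algorithm that serves any traffic demand with a schedule at most a constant times longer than the best time-sharing of feasible sets. The constant depends only on the path-loss exponent, the SINR threshold and the outage constraint. Section \ref{sec:ext} gives the same guarantee for the physical model without fading, for maximum-weight scheduling, and for joint routing and scheduling with one antenna.

We then determine what receive antennas are worth (Theorem \ref{thm:gain}). Let $\chi_n$ be the least number of slots needed to serve every link once with $n$ antennas per receiver, and let $\Delta$ be the ratio of the longest to the shortest link. In every network,
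\[
\frac{\chi_1}{Cn} \;\le\; \chi_n \;\le\; C\Big(\frac{\chi_1}{n} + \log\big(2\min\{N,\Delta\}\big)\Big).
\]
For links of equal length, as in \cite{JAW}, $\chi_n$ is therefore of order $1+\chi_1/n$, wherever the links are placed. Some restriction on the geometry is necessary, since there are networks in which $\chi_n=\chi_1$ is of order at least $\log N/\log(2n)$.

The proofs rest on one observation. Up to constant factors, interference is the potential in an electrical network that has one vertex for each location and scale. The constants are paid once, on passing to this network, where the minimum principle holds exactly. Our algorithm fills each slot by minimizing an energy. The minimum principle then compares it with an arbitrary schedule, slot after slot, with no accumulation of losses.

\subsection{Related Work}

The MMSE outage probability is known exactly for fixed interferers \cite{GSC98} and for Poisson interferers \cite{ACG10}. Non-homogeneous and clustered layouts are treated in \cite{ZhuGov}, spectral efficiency scaling in \cite{LBH}, and decoding of interference in \cite{BET,ZhaHae}. These works take the active transmitters as given or as random, and do not optimize the schedule.

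The algorithmic study of the physical model began with \cite{MosWat06}. Scheduling with uniform power is NP-hard \cite{GOW07}. A feasible set of nearly maximum cardinality can be found within a constant factor \cite{GHW14}, and removing such sets repeatedly gives a ratio of $O(\log N)$. Treating each length class separately gives $O(\log\Delta)$ \cite{GOW07}. A constant ratio announced in \cite{HalWat09} was later withdrawn, and \cite{HKT20} exhibits limits of the standard families of algorithms. Multihop throughput has likewise been approximated within logarithmic factors \cite{Chafekar08,EMM11}. To our knowledge these were the best guarantees for uniform power. Other power rules lead to different problems: with unrestricted power control the best known scheduling ratio is $O(\log^*\Delta)$ \cite{HalTon15}, which we do not improve.

We use several standard tools. These are the potential theory of $M$-matrices and electrical networks \cite{DMS14,LyoPer}, the idea of turning a power law into a local equation by adding a scale variable \cite{CafSil07}, the quadtree of the fast multipole method \cite{GreRok87}, and the set-splitting argument of \cite{HalWat09}. The contribution here is the comparison argument of Section \ref{sec:converse} and its application to scheduling.

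\vspace{.2in}

Section \ref{sec:model} sets up the model. Section \ref{sec:main} proves the main results, Section \ref{sec:ext} extends them, and Section \ref{sec:conc} concludes. Three supporting lemmas are proved in the appendices.

\section{System Model and Metrics}
\label{sec:model}

Link $i\in\{1,\dots,N\}$ has a transmitter at $s_i\in\mathbb{R}^2$, a receiver at $r_i\in\mathbb{R}^2$, and length $d_i=|s_i-r_i|>0$. Until Section \ref{sec:e2e}, different links use different nodes. Every transmitter has one antenna and power $\rho$, every receiver has $n$ antennas, the noise power is $\eta\ge0$, and the path-loss exponent is $\alpha>2$. The fading vectors $\bh_{ji}\in\mathbb{C}^n$ have iid unit-variance complex Gaussian entries. They are known to the receivers but not to the scheduler. When the set $S$ is active, the MMSE filter of link $i\in S$ attains
\begin{equation}
\sinr_i = d_i^{-\alpha}\,\bh_{ii}^\dagger\Big(\frac{\eta}{\rho}{\bf I}+\sum_{j\in S\setminus\{i\}}|s_j-r_i|^{-\alpha}\bh_{ji}\bh_{ji}^\dagger\Big)^{-1}\bh_{ii},
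\end{equation}
which is read as infinite if the matrix is singular.

Fix $\beta>0$ and $0<\epsilon\le 1/2$. The set $S$ is \emph{feasible} if $\prob[\sinr_i\le\beta]\le\epsilon$ for every $i\in S$. We assume that each link has a margin against noise alone:
\begin{equation}\label{eq:margin}
\beta/\snr_i\le \epsilon n/2,\qquad \snr_i=\rho d_i^{-\alpha}/\eta .
\end{equation}

The letters $c$ and $C$ denote positive constants that depend only on $\alpha,\beta,\epsilon$ and may change from line to line, and $x\asymp y$ means $cy\le x\le Cy$. Sets of links are identified with their indicator vectors. Inequalities and minima between vectors are taken entry by entry.

\subsection{Performance Metrics}

A \emph{demand} is a vector $b$ of positive integers. A \emph{schedule} for $b$ is a sequence of feasible sets in which link $i$ appears $b_i$ times, and $\chi_n(b)$ is the least length of such a sequence. We write $\chi_n=\chi_n(\one)$.

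The \emph{throughput region} $\R$ is the convex hull of the feasible sets, including the empty set. It consists of the vectors of activity fractions that some medium access protocol can sustain. The shortest time in which time-sharing can serve $b$ is
\begin{equation}
\chi^*_n(b)=\min\{K: b\in K\R\},\qquad 1\le\chi_n^*(b)\le\chi_n(b).
\end{equation}

\subsection{Outage and Load}

Give link $i$ the \emph{radius} $\ell_i=\beta^{1/\alpha}d_i$. For $\nu\in\mathbb{R}_+^N$, define the \emph{load} of $\nu$ on link $i$ as
\begin{equation}
A_i(\nu)=\sum_j \nu_j a_{ji},\qquad a_{ji}=\Big(\frac{\ell_i}{\ell_i+|s_i-s_j|}\Big)^{\alpha}.
\end{equation}
A nearby interferer contributes about one unit of load, and a distant one contributes in proportion to its power. An array of $n$ antennas absorbs a load of order $n$:

\begin{lemma}\label{lem:load}
(a) Single links are feasible, and so are subsets of feasible sets.
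(b) If $S$ is feasible, then $A_i(S)\le Cn$ for all $i\in S$.
(c) If $\Theta\ge1$ and $A_i(S)\le\Theta n$ for all $i\in S$, then $S$ can be split in polynomial time into at most $C\Theta^2$ feasible sets.
\end{lemma}
\begin{IEEEproof}
See Appendix \ref{app:load}.
\end{IEEEproof}

\section{Main Results: Scheduling in an Arbitrary Geometry}
\label{sec:main}

\begin{theorem}\label{thm:main}
There is an algorithm that, for every network, every $n$ and every demand $b$, outputs a schedule of length at most $C\chi_n^*(b)$. Its running time is polynomial in the size of the input and in $\sum_i b_i$. In particular, $\chi_n(b)\asymp\chi_n^*(b)$.
\end{theorem}

After introducing the potential, we prove the theorem in two parts. We define a procedure that runs for some number $T$ of rounds, and show that it yields a schedule of length at most $CT$. We then show that $T\le\lceil 2\chi_n^*(b)\rceil\le3\chi_n^*(b)$.

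\subsection{Interference as a Potential}

A \emph{Stieltjes matrix} is a symmetric positive definite matrix whose off-diagonal entries are nonpositive.

\begin{lemma}\label{lem:green}
One can compute in polynomial time a symmetric $N\times N$ matrix $G^0$ with
\begin{equation}\label{eq:green}
G^0_{ij}\asymp\big(\ell_i+\ell_j+|s_i-s_j|\big)^{-\alpha},
\end{equation}
such that $G^0+R$ is the inverse of a Stieltjes matrix for every diagonal matrix $R$ with positive diagonal.
\end{lemma}
\begin{IEEEproof}
See Appendix \ref{app:green}.
\end{IEEEproof}

By (\ref{eq:green}), $(G^0\nu)_i\le C\ell_i^{-\alpha}A_i(\nu)$. Lemma \ref{lem:load}(b) therefore provides a constant $C_0\ge1$ such that, with $\theta_i=C_0n\ell_i^{-\alpha}$, every feasible set $\sigma$ has $(G^0\sigma)_i\le\theta_i/4$ at each of its members. Put
\begin{equation}
G=G^0+\tfrac14{\rm diag}(\theta),\qquad L=G^{-1}.
\end{equation}
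We call $G\nu$ the \emph{potential} of $\nu$. Then
\begin{equation}\label{eq:feas}
(G\sigma)_i\le\theta_i/2\qquad\text{whenever $\sigma$ is feasible and $\sigma_i=1$.}
\end{equation}
The Stieltjes property enters through two classical facts.

\begin{lemma}\label{lem:min}
(a) If $(Lf)_i\ge0$ at every $i$ with $f_i<0$, then $f\ge0$.
(b) If $f\le g$ and $f_i=g_i$, then $(Lf)_i\ge(Lg)_i$.
\end{lemma}
\begin{IEEEproof}
Part (b) holds because the off-diagonal entries of $L$ are nonpositive. For (a), write $f=f^+-f^-$, where the two parts have disjoint supports. Then
\[
0\le (f^-)^{T}Lf=(f^-)^TLf^+-(f^-)^TLf^-\le-(f^-)^TLf^-,
\]
and positive definiteness gives $f^-=0$.
\end{IEEEproof}

\subsection{Achievability: Peeling by Energy Minimization}

Set $b^0=b$. In round $t=1,2,\dots$ compute
\begin{equation}\label{eq:peel}
\nu^t=\arg\min\Big\{\tfrac12\nu^TG\nu-\theta^T\nu \;:\; 0\le\nu\le b^{t-1}\Big\},\qquad b^t=b^{t-1}-\nu^t,
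\end{equation}
and let $T$ be the first round with $b^T=0$. Thus $\nu^t$ is a fractional slot and $b^t$ is the demand that remains. Each round is a strictly convex quadratic program, which can be solved exactly in polynomial time \cite{KTK79}.\footnote{The conductances in Appendix \ref{app:green} and the thresholds $\theta_i$ may be rounded to rational numbers within one percent, which changes only the constants. Each round multiplies the common denominator of $b^t$ by at most one minor of $G$ (with the data scaled to integers), so all numbers keep polynomial length.}

Write $u^t=G\nu^t$ and $V^t=Gb^t$, so that $V^{t-1}-V^t=u^t$. The optimality conditions of (\ref{eq:peel}) are
\begin{equation}\label{eq:kkt}
\nu^t_i>0\;\Rightarrow\; u^t_i\le\theta_i,\qquad\qquad b^t_i>0\;\Rightarrow\; u^t_i\ge\theta_i .
\end{equation}
In words, a link is served only in slots where it tolerates the potential, and it is left waiting only if it is blocked.

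\begin{lemma}\label{lem:round}
Let $\nu^1,\dots,\nu^T\in[0,1]^N$ sum to an integer vector $b$, and let $\Theta\ge1$. Suppose that $(G^0\nu^t)_i\le\Theta\ell_i^{-\alpha}$ whenever $\nu_i^t>0$. Then one can find in polynomial time sets $S_1,\dots,S_T$ that contain each link $i$ exactly $b_i$ times and satisfy $A_i(S_t)\le C\Theta$ for all $i\in S_t$.
\end{lemma}
\begin{IEEEproof}
See Appendix \ref{app:round}.
\end{IEEEproof}

Since $G_{ii}\ge\theta_i/4$, the first condition in (\ref{eq:kkt}) gives $\nu^t_i\le4$. Replace each $\nu^t$ by four copies of $\nu^t/4$, apply Lemma \ref{lem:round} with $\Theta=C_0n$, and split the resulting sets by Lemma \ref{lem:load}(c). This produces a schedule for $b$ of length at most $CT$.

\subsection{Converse: No Schedule Is Much Shorter}
\label{sec:converse}

First, the potentials of successive rounds decrease:
\begin{equation}\label{eq:mono}
u^{t+1}\le u^t .
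\end{equation}
Indeed, if $\nu_i^{t+1}>0$ then $b_i^t>0$, so $u^{t+1}_i\le\theta_i\le u^t_i$ by (\ref{eq:kkt}). Hence $\nu_i^{t+1}=0$ wherever $f=u^t-u^{t+1}$ is negative, and there $(Lf)_i=\nu_i^t\ge0$. Lemma \ref{lem:min}(a) gives (\ref{eq:mono}).

We also set $u^0=\theta+Gb$. Then (\ref{eq:mono}) holds for $t=0$, and for all $m\ge1$
\begin{equation}\label{eq:blocked}
b_i^{m-1}>0\;\Rightarrow\; u_i^{m-1}\ge\theta_i .
\end{equation}

Now take any $b'\in K\R$. Write $b'=\int_0^K\sigma(s)\,ds$, where $\sigma(s)$ is a piecewise constant family of feasible sets, and let $p(s)=G\sigma(s)$. We measure this competing schedule against our own potentials:
\begin{gather*}
\Phi^m=\int_0^K\min\{p(s),u^m\}\,ds,\\
h_i^m=\big|\{s: p_i(s)>u_i^m,\ \sigma_i(s)=0\}\big|,\qquad
e_i^m=\big|\{s: p_i(s)>u_i^m,\ \sigma_i(s)=1\}\big|,
\end{gather*}
where $|\cdot|$ is Lebesgue measure. For $m\ge1$ these quantities satisfy
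\begin{align}
&\Phi^0=Gb',\quad \Phi^m\le Ku^m,\quad 0\le e^m\le b',\quad\text{and } e_i^m=0\text{ if }u_i^m\ge\theta_i, \label{eq:R0}\\
&(L\Phi^m)_i\ge(h_i^m+e_i^m)\,\nu_i^m+b'_i-e_i^m, \label{eq:R1}\\
&\Phi^{m-1}_i-\Phi^m_i\le\big(h_i^m+\tfrac12e_i^m\big)\big(u_i^{m-1}-u_i^m\big)\quad\text{if }u_i^{m-1}\ge\theta_i. \label{eq:R2}
\end{align}

Relation (\ref{eq:R0}) follows from $p(s)\le G\one\le u^0$ and (\ref{eq:feas}). For (\ref{eq:R1}), apply Lemma \ref{lem:min}(b) at each time $s$: the $i$th entry of $L\min\{p(s),u^m\}$ is at least $\nu_i^m$ if $p_i(s)>u_i^m$, and at least $\sigma_i(s)$ otherwise. For (\ref{eq:R2}), the difference $\min\{p_i(s),u_i^{m-1}\}-\min\{p_i(s),u_i^m\}$ vanishes unless $p_i(s)>u_i^m$, and it never exceeds $u_i^{m-1}-u_i^m$. If moreover $\sigma_i(s)=1$, then by (\ref{eq:feas}) it is at most $\theta_i/2-u_i^m\le(u_i^{m-1}-u_i^m)/2$.

The next lemma is the heart of the paper. It uses nothing about the competing schedule except these linear relations.

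\begin{lemma}\label{lem:compare}
Let $M\ge2K$ be an integer. If (\ref{eq:R0})--(\ref{eq:R2}) for $1\le m\le M$ have a solution $(\Phi,h,e)$ with $b'=b$, then $b^M=0$.
\end{lemma}
\begin{IEEEproof}
We show by induction on $m$ that
\begin{equation}\label{eq:inv}
V^m\le2\Phi^m-m\,u^m .
\end{equation}
This holds for $m=0$ because $V^0=\Phi^0\ge0$. For $m\ge1$, let $f=2\Phi^m-mu^m-V^m$ and fix $i$ with $f_i<0$. By Lemma \ref{lem:min}(a), it suffices to show that $(Lf)_i\ge0$. Write $h=h_i^m$, $e=e_i^m$ and $\nu=\nu_i^m$. From (\ref{eq:R1}),
\begin{equation}\label{eq:Lf}
(Lf)_i\ge(2h+2e-m)\,\nu+2(b_i-e)-b_i^m .
\end{equation}
If $b_i^{m-1}=0$, then $\nu=b_i^m=0$ and the right side is nonnegative.

Suppose that $b_i^{m-1}>0$. By (\ref{eq:blocked}) we may use (\ref{eq:R2}). The induction hypothesis and $f_i<0$ give
\begin{align*}
u_i^m=V_i^{m-1}-V_i^m&<2\big(\Phi_i^{m-1}-\Phi_i^m\big)-(m-1)\big(u_i^{m-1}-u_i^m\big)+u_i^m\\
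&\le\big(2h+e-m+1\big)\big(u_i^{m-1}-u_i^m\big)+u_i^m .
\end{align*}
In view of (\ref{eq:mono}), this forces $2h+e>m-1$. Thus (\ref{eq:Lf}) becomes
\[
(Lf)_i\ge(e-1)\,\nu+2(b_i-e)-b_i^m ,
\]
and three cases remain.
\begin{itemize}
\item If $b_i^m>0$, then $u_i^m\ge\theta_i$ and so $e=0$. The right side equals $2b_i-b_i^{m-1}\ge0$.
\item If $b_i^m=0$ and $e\ge1$, the right side is nonnegative because $e\le b_i$.
\item If $b_i^m=0$ and $e<1$, then $\nu\le b_i$ and $b_i\ge1$ show that it is at least $b_i(1+e)-2e\ge0$.
\end{itemize}
This proves (\ref{eq:inv}). Together with $\Phi^M\le Ku^M$ it gives $Gb^M\le(2K-M)u^M\le0$. All entries of $G$ are positive, so $b^M=0$.
\end{IEEEproof}

Taking $K=\chi_n^*(b)$ and $b'=b$ gives $T\le\lceil2\chi_n^*(b)\rceil$. This completes the proof of Theorem \ref{thm:main}.

\subsection{The Gain from Receive Antennas}

In this subsection every link has unit demand, (\ref{eq:margin}) is assumed with $n=1$, and $\Delta=\max_i d_i/\min_i d_i$.

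\begin{theorem}\label{thm:gain}
(a) In every network and for every $n$,
\begin{equation}\label{eq:gain}
\frac{\chi_1}{Cn}\le\chi_n\le C\Big(\frac{\chi_1}{n}+\log\big(2\min\{N,\Delta\}\big)\Big).
\end{equation}
(b) For all positive integers $n$ and $K$, there is a network of at most $(Cn)^K$ links with $\chi_n=\chi_1=K$.
\end{theorem}
\begin{IEEEproof}
\emph{Lower bound in (a).} Replace each set $\sigma$ of an optimal $n$-antenna schedule by $n$ copies of $\sigma/n$. These satisfy the hypothesis of Lemma \ref{lem:round} with $\Theta=C_0$. Lemma \ref{lem:load}(c), applied with one antenna, then gives $\chi_1\le Cn\chi_n$.

\emph{Upper bound in (a).} Let $G$, $L$ and $\theta$ be those defined for \emph{one} antenna, and let $\sigma^1,\dots,\sigma^K$ be an optimal one-antenna schedule, so that $K=\chi_1$. Run (\ref{eq:peel}) on $b=\one$ with the thresholds $n\theta$. For $0\le r\le K$, let $w_i^r$ be the sum of the $K-r$ smallest among $(G\sigma^1)_i,\dots,(G\sigma^K)_i$. Put $U=G\one$. We claim that
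\begin{equation}\label{eq:psi}
V^m\le\Psi^m\triangleq\min_{0\le r\le K}\big(w^r+2^{r/n-m}U\big).
\end{equation}

This is clear for $m=0$. Let $m\ge1$, suppose that $V_i^m>\Psi_i^m$, and let $r$ attain the minimum at $i$. Let $E$ index the $K-r$ slots of smallest potential at $i$. The vector $G\big(\sum_{k\in E}\sigma^k+2^{r/n-m}\one\big)$ lies above $\Psi^m$ and equals it at $i$, so Lemma \ref{lem:min}(b) gives
\[
(L\Psi^m)_i\ge\sum_{k\in E}\sigma_i^k .
\]
By Lemma \ref{lem:min}(a), it is enough to show that this is at least $b_i^m$. We may assume that $b_i^m>0$. With $z=2^{r/n-m}U_i$, the induction hypothesis gives
\[
n\theta_i\le u_i^m=V_i^{m-1}-V_i^m<\Psi_i^{m-1}-\Psi_i^m\le z .
\]
If $r\ge1$, the minimality of $r$ shows that the $r$th largest slot potential at $i$ is
\[
w_i^{r-1}-w_i^r\ge(1-2^{-1/n})\,z\ge\frac{z}{2n}>\frac{\theta_i}{2}.
\]
By (\ref{eq:feas}), the slot that contains link $i$ therefore belongs to $E$. This is also true if $r=0$. Hence $(L\Psi^m)_i\ge1\ge b_i^m$, and (\ref{eq:psi}) follows.

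Let $D=\max_iA_i(\one)$, so that $U\le CD\theta$. If $b_i^m>0$, then (\ref{eq:psi}) with $r=K$ gives
\[
n\theta_i\le V_i^{m-1}\le2^{K/n-m+1}\,CD\theta_i .
\]
The procedure thus stops within $K/n+\log_2(2+CD/n)+1$ rounds. Lemmas \ref{lem:round} and \ref{lem:load}(c) convert each round into at most $C$ sets that are feasible with $n$ antennas.

It remains to bound $D$. Clearly $D\le N$. Also, by Lemma \ref{lem:load}(b), a square of side $\min_i\ell_i$ contains at most $C$ transmitters of any one-antenna feasible set, and so at most $C\chi_1$ transmitters in all. Summing over a grid of such squares and using $\alpha>2$ gives $D\le C\Delta^2\chi_1$. Either bound can be inserted in $\log_2(2+CD/n)$, and (\ref{eq:gain}) follows.

\emph{Part (b).} Let $C_1$ be the constant of Lemma \ref{lem:load}(b), and let $M=\lfloor2^\alpha C_1n\rfloor+1$. The network $\mathcal N_1$ is a single link, of level 1. The network $\mathcal N_k$ consists of one link $i$ of level $k$, together with $M$ shrunken copies of $\mathcal N_{k-1}$ placed at distinct points within distance $\ell_i$ of $s_i$. It has at most $(M+1)^{k-1}$ links. If the copies are small enough at every stage, then links of equal level interfere arbitrarily little with one another. Each level of $\mathcal N_K$ is then feasible with one antenna (see Appendix \ref{app:load}), and $\chi_n\le\chi_1\le K$.

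Conversely, $\mathcal N_k$ cannot be split into $k-1$ sets whose members all have load at most $C_1n$. Loads are invariant under scaling, so by induction each of the $M$ copies would meet every one of the $k-1$ sets. The set containing the level-$k$ link would then put a load of at least $2^{-\alpha}M>C_1n$ on it. Hence $\chi_n\ge K$.
\end{IEEEproof}

Theorem \ref{thm:gain} gives a precise form to the conjecture of \cite{JAW}. No geometry and no schedule can extract more than a linear gain from the antennas. The linear gain is attained as soon as $\chi_1\ge n\log(2\min\{N,\Delta\})$. When the link lengths are comparable, it persists until a constant number of slots suffices. It can fail only if the link lengths span many scales.

\section{Generalizations and Extensions of the Model}
\label{sec:ext}

The proof of Theorem \ref{thm:main} used feasibility only through Lemma \ref{lem:load}, and it placed no restriction on the radii. We now use this freedom to remove the fading, to optimize over the throughput region, and to allow several hops.

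\subsection{The Physical Model without Fading}

In the physical model \cite{GupKum00}, $n=1$ and $S$ is feasible if
\[
\frac{\rho d_i^{-\alpha}}{\eta+\sum_{j\in S\setminus\{i\}}\rho|s_j-r_i|^{-\alpha}}\ge\beta\qquad\text{for all }i\in S.
\]
No noise margin is needed here. We assume only that $\snr_i>\beta$, and redefine the radius by $\ell_i^{-\alpha}=d_i^{-\alpha}/\beta-\eta/\rho$. Appendix \ref{app:load} shows that Lemma \ref{lem:load} still holds, which gives the following.

\begin{corollary}\label{cor:sinr}
Link scheduling with uniform power in the physical model, in the plane with $\alpha>2$, has a polynomial-time approximation algorithm whose ratio depends only on $\alpha$ and $\beta$. The guarantee holds even against fractional schedules.
\end{corollary}

\subsection{The Throughput Region}

Because Lemma \ref{lem:compare} concerns a linear system, the algorithm can certify its own failures. The following holds with or without fading.

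\begin{theorem}\label{thm:sep}
There is a polynomial-time algorithm that, given $\lambda\in[0,1]^N$, returns either a time-sharing of feasible sets that achieves at least $\lambda/C$, or a linear inequality that holds on $\R$ and is violated by $\lambda$.
\end{theorem}
\begin{IEEEproof}
Let $b_i=\lfloor N\lambda_i\rfloor+1$ and $K=2N$, and run (\ref{eq:peel}) for $M=2K$ rounds. If $b^M=0$, we obtain a schedule of length at most $CN$ for $b\ge N\lambda$. This is the first alternative.

Otherwise, regard (\ref{eq:R0})--(\ref{eq:R2}) for $1\le m\le M$ as a linear system of polynomial size in the unknowns $(b',\Phi,h,e)$. The set $\mathcal P$ of vectors $b'$ for which it is solvable contains $K\R$. By Lemma \ref{lem:compare}, it does not contain $b$. Linear programming duality yields, in polynomial time, a vector $y$ and a number $\gamma$ with
\[
y^Tb>\gamma\ge y^Tb'\qquad\text{for all }b'\in\mathcal P.
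\]
Subsets of feasible sets are feasible, so the positive part $y^+$ satisfies $(y^+)^T\sigma\le\gamma/K$ for every feasible $\sigma$. In particular, $y_i^+\le\gamma/K$ for each $i$. Therefore
\[
\gamma<(y^+)^Tb\le N(y^+)^T\lambda+\gamma/2,
\]
that is, $(y^+)^T\lambda>\gamma/K$. The inequality $(y^+)^Tx\le\gamma/K$ is the one required.
\end{IEEEproof}

Theorem \ref{thm:sep} is an approximate separation routine, and it is used in the standard way \cite{GLS88,Jansen03}. Consider a linear program that includes the constraint $\lambda\in\R$, and fix a target value. Run the ellipsoid method with this routine, and stop if it returns a schedule at a point that satisfies all the other constraints. The inequalities it returns have polynomial size and are valid for $\R$. So if the target does not exceed the optimum, the method cannot end by certifying infeasibility. It must stop at a point $\lambda$ that meets the target, together with a time-sharing that achieves $\lambda/C$. A binary search over the target finishes the optimization.

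For the objective $\sum_iy_i\lambda_i$, one of the sets in this time-sharing has weight at least a constant fraction of the optimum.

\begin{corollary}\label{cor:mw}
For any nonnegative link weights, a feasible set whose weight is within a constant factor of the maximum can be found in polynomial time.
\end{corollary}

\subsection{End-to-End Throughput}
\label{sec:e2e}

Finally, let $n=1$, with or without fading, and let the links be any collection of ordered pairs from a set of nodes, subject to the SNR assumptions above. A feasible set must now also use each node at most once.

Parts (a) and (b) of Lemma \ref{lem:load} are unaffected. For part (c), suppose that links $i$ and $j$ share a node and that $d_j\le d_i$. Then $|s_i-s_j|\le2d_i\le C\ell_i$, so $a_{ji}\ge c$. In a set with loads at most $\Theta$, each link thus shares a node with at most $C\Theta$ links that are no longer than itself. Greedy coloring in order of length splits the set into $C\Theta$ node-disjoint sets. Part (c) therefore holds with $C\Theta^3$ in place of $C\Theta^2$, which suffices because it is only used with constant $\Theta$.

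Given source--destination pairs with rate requirements, the largest common multiple of the requirements that can be carried by store-and-forward routing is the value of a linear program. It is a multicommodity flow whose vector of link activities lies in $\R$. The method of the previous subsection applies.

\begin{corollary}\label{cor:e2e}
For any placement of single-antenna nodes in the plane with a common power, and any traffic requirements, routes and a schedule that achieve a constant fraction of the largest multihop throughput can be computed in polynomial time.
\end{corollary}

\section{Conclusion}
\label{sec:conc}

The throughput that scheduling can extract from an ad hoc network with a common transmit power can be found to within a constant factor, for every geometry and any number of receive antennas. The reason is that path loss is comparable to an electrical potential, so that a schedule built by energy minimization can be compared exactly with any other. The same comparison shows that the linear gain from receive antennas in \cite{JAW} does not depend on the Poisson model. It holds in every network, apart from an additive term that is logarithmic in the spread of link lengths.

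We have not optimized the constants, and the algorithm is centralized. Our bounds concern receivers that treat interference as noise, and they say nothing about Shannon capacity. Two natural problems remain open: a constant ratio under power control, and a multihop guarantee whose constant is independent of the number of antennas.

\appendices

\section{Proof of Lemma \ref{lem:load}}\label{app:load}

Let
\[
q_{ji}=\frac{\ell_i^\alpha}{\ell_i^\alpha+|s_j-r_i|^\alpha},\qquad q_i(S)=\sum_{j\in S\setminus\{i\}}q_{ji}.
\]
In both models $d_i\le\beta^{-1/\alpha}\ell_i$. Hence $\ell_i+|s_j-r_i|\asymp\ell_i+|s_j-s_i|$, and $q_{ji}\asymp a_{ji}$.

With fading we use the outage formula of Gao, Smith and Clark \cite{GSC98}, which can be stated as follows. Let $Z$ be the sum of a Poisson variable with mean $\beta/\snr_i$ and Bernoulli variables with means $q_{ji}$, $j\in S\setminus\{i\}$, all independent. Then
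\begin{equation}
\prob[\sinr_i\le\beta]=\prob[Z\ge n].
\end{equation}
In particular, removing links from $S$ cannot increase the outage probability. If $q_i(S)\le\epsilon n/2$, then $\E Z\le\epsilon n$ by (\ref{eq:margin}), and Markov's inequality bounds the outage probability by $\epsilon$. If $q_i(S)\ge4n$, then Chebyshev's inequality and ${\rm Var}\,Z\le\E Z$ give
\[
\prob[Z<n]\le\frac{\E Z}{(3\,\E Z/4)^2}\le\frac49,
\]
so the outage probability exceeds $1/2\ge\epsilon$. Thus
\begin{equation}\label{eq:sandwich}
\max_{i\in S}q_i(S)\le\epsilon n/2\quad\Rightarrow\quad S\text{ is feasible}\quad\Rightarrow\quad\max_{i\in S}q_i(S)\le4n .
\end{equation}

Without fading, $S$ is feasible exactly when $\sum_{j\in S\setminus\{i\}}x_{ji}\le1$ for all $i\in S$, where $x_{ji}=(\ell_i/|s_j-r_i|)^\alpha$. Since $q_{ji}=x_{ji}/(1+x_{ji})$, we have $q_{ji}\le x_{ji}$, and $x_{ji}\le2q_{ji}$ when $q_{ji}\le1/2$. So (\ref{eq:sandwich}) holds in this model too, with $n=1$ and any $\epsilon\le1$. Parts (a) and (b) follow in both models.

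For part (c) we follow \cite{HalWat09}. By hypothesis, $q_i(S)\le C\Theta n$ for $i\in S$. Let $k=\lceil4C\Theta/\epsilon\rceil$. Go through $S$ in some order, and put each link $i$ into the one of $k$ groups whose current members have the least sum of $q_{ji}$. Then split each group into $k$ subgroups by the same rule, in the reverse order. Within its subgroup, each link receives at most $C\Theta n/k$ from earlier links and at most $C\Theta n/k$ from later ones. The total is at most $\epsilon n/2$, so all $k^2$ subgroups are feasible.

\section{Proof of Lemma \ref{lem:green}}\label{app:green}

\emph{The network.} Choose a root square of side $2^J\ge\max_i\ell_i$ that contains all the transmitters, and subdivide it dyadically. Write $|Q|$ for the side of a square $Q$. Let $Q_i$ be the dyadic square that contains $s_i$ and has $\ell_i/2<|Q_i|\le\ell_i$. The vertices of the network are the dyadic squares that contain a transmitter and have side at least $\min_i|Q_i|$. Their number is polynomial in the size of the input.

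Join each vertex $Q$ to its parent, and to each of the at most eight vertices of equal size that touch it, by an edge of conductance $|Q|^\alpha$. The parent of the root is the ground. Let $g$ be the inverse of the grounded Laplacian, and set $G^0_{ij}=g(Q_i,Q_j)$.

Given $R$, attach a new vertex $i$ to each $Q_i$ by an edge of resistance $R_{ii}$. The inverse of the enlarged grounded Laplacian, restricted to the new vertices, is $G^0+R$. So $(G^0+R)^{-1}$ is a Schur complement of a Stieltjes matrix, and is itself a Stieltjes matrix \cite{DMS14}.

To prove (\ref{eq:green}), it suffices to show that
\begin{equation}\label{eq:gq}
g(Q,Q')\asymp\big(2^{k_1}+\delta\big)^{-\alpha},
\end{equation}
where $2^{k_1}=\max\{|Q|,|Q'|\}$ and $\delta$ is the distance between the centers of $Q$ and $Q'$.

\emph{The random walk.} Consider the walk that chooses edges in proportion to their conductances. Then $g(Q,Q')$ is the expected number of visits to $Q'$ from $Q$ before the ground is reached, divided by the total conductance at $Q'$ \cite{LyoPer}. The edges from $Q$ to its children have total conductance at most $4(|Q|/2)^\alpha<|Q|^\alpha$, so the total conductance at $Q$ is at most $10|Q|^\alpha$. Every edge is therefore taken with probability at least $2^{-\alpha}/10$. The walk moves up with probability at least $1/10$, and it moves up at least as often as down. Bounding the effective resistance to the ground by that of the chain of ancestors, we get
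\begin{equation}\label{eq:diag}
\tfrac1{10}|Q|^{-\alpha}\le g(Q,Q)\le2|Q|^{-\alpha}.
\end{equation}

Start the walk at a square of side at most $2^k$, and stop it when it reaches side $2^{k+1}$. (The ground counts as a square of side $2^{J+1}$ concentric with the root.) Let $\Lambda$ be the total distance traveled by the center. A step from $Q$ moves the center by at most $2|Q|$, and it increases the side by at least $|Q|/20$ in expectation. Optional stopping gives $\E\Lambda\le80\cdot2^k$ from every such start. By Markov's inequality and the strong Markov property,
\begin{equation}\label{eq:tail}
\prob\big[\Lambda>162\,u\,2^k\big]\le2^{-u},\qquad u=1,2,\dots
\end{equation}

For $k_1\le k\le J$, let $B_k$ and $B'_k$ be the first squares of side $2^k$ visited by independent walks from $Q$ and from $Q'$.

\emph{Upper bound.} Let $g_k$ be the Green function of the walk killed on reaching side $2^{k+1}$. Thus $g_J=g$, and we put $g_{k_1-1}(Q,Q')=0$. The strong Markov property and the symmetry of $g_k$ give
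\[
g_k(Q,Q')-g_{k-1}(Q,Q')=\E\,g_k(B_k,Q')=\E\,g_k(B_k,B'_k).
\]
By (\ref{eq:diag}), $g_k(B_k,B_k')$ is at most $2\cdot2^{-k\alpha}$ times the probability that a third walk, started at $B_k$, hits $B_k'$ before it is killed. If it does, the three walks together travel a distance of at least $\delta$. Applying (\ref{eq:tail}) to each of them,
\[
g(Q,Q')\le\sum_{k\ge k_1}C\,2^{-k\alpha}e^{-c\delta/2^k}\le C\big(2^{k_1}+\delta\big)^{-\alpha}.
\]

\emph{Lower bound.} Let $k$ be the least integer with $k\ge k_1$ and $2^k\ge\delta/2$. Then $k\le J$ and $2^k\le2^{k_1}+\delta$. The same decomposition, without killing, gives $g(Q,Q')\ge\E\,g(B_k,B_k')$. By (\ref{eq:tail}), with probability at least $1/4$ the centers of $B_k$ and $B_k'$ are within $326\cdot2^k<2^{k+9}$ of each other. Their ancestors of side $2^{\min\{k+9,J\}}$ are then equal or touch, so a path of at most $19$ edges leads from $B_k$ to $B_k'$. On this event,
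\[
g(B_k,B_k')\ge(2^{-\alpha}/10)^{19}\,g(B_k',B_k')\ge c\,2^{-k\alpha}.
\]
This proves (\ref{eq:gq}).

\section{Proof of Lemma \ref{lem:round}}\label{app:round}

\emph{From potential to load.} Fix $t$, write $\nu=\nu^t$, and let $\nu_i>0$. Let
\[
F=\{j:\nu_j>0,\ \ell_j>\ell_i+|s_i-s_j|\}.
\]
For the other $j$ in the support of $\nu$, (\ref{eq:green}) gives $a_{ji}\le C\ell_i^\alpha G^0_{ij}$. These links contribute at most $C\Theta$ to $A_i(\nu)$. If $F$ is not empty, let $m\in F$ have the largest radius. Every $j\in F$ satisfies $\ell_m+\ell_j+|s_m-s_j|\le4\ell_m$, so
\[
\sum_{j\in F}\nu_j\le C\ell_m^\alpha(G^0\nu)_m\le C\Theta .
\]
Since $a_{ji}\le1$, we conclude that $A_i(\nu^t)\le C\Theta$ whenever $\nu_i^t>0$.

\emph{Rounding.} For a dyadic square $Q$, let $\nu^t(Q)$ be the sum of $\nu_j^t$ over the links with $s_j\in Q$. Build a flow network that contains, for each $t$, one copy of the tree of squares of Appendix \ref{app:green}. Its arcs are as follows:
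\begin{itemize}
\item from the source to each link $i$, with capacity $b_i$;
\item from link $i$ to the leaf containing $s_i$ in copy $t$, with capacity $\lceil\nu_i^t\rceil\in\{0,1\}$;
\item from each square $Q$ in copy $t$ to its parent (from the root, to the sink), with capacity $\lceil\nu^t(Q)\rceil$.
\end{itemize}
The vectors $\nu^t$ define a flow of value $\sum_ib_i$. The capacities are integers, so an integral flow of the same value exists and can be found in polynomial time. It defines sets $S_t$, contained in the supports of the $\nu^t$, that include each link $i$ exactly $b_i$ times. Each $S_t$ has at most $\nu^t(Q)+1$ transmitters in any square $Q$ of the tree.

Fix $i\in S_t$. For $|Q_i|\le2^k\le2^J$, let $W_k$ be the union of the square of side $2^k$ that contains $s_i$ and the at most eight squares of that size that touch it. These regions increase with $k$, and the least $k$ with $s_j\in W_k$ satisfies $2^k\asymp\ell_i+|s_i-s_j|$. Therefore
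\[
a_{ji}\asymp\sum_{k:\,s_j\in W_k}\big(\ell_i/2^k\big)^\alpha .
\]
Summing over $j\in S_t$,
\[
A_i(S_t)\le C\sum_k\big(\ell_i/2^k\big)^\alpha\big(\nu^t(W_k)+9\big)\le C\big(A_i(\nu^t)+1\big)\le C\Theta .
\]

\end{document}
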